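\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ga}{\Gamma}
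\newcommand{\fin}{\mathrm{fin}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\sub}{\mathrm{sub}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Griff}{Griff}

\title{Hecke theory for meromorphic automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the coherent cohomology of a connected Shimura variety is determined, in every degree and every weight, by the action of finitely many Hecke operators on meromorphic automorphic forms: it is the local cohomology of this Hecke module. We also determine the Hecke-finite meromorphic forms modulo Bol operators in dimension at most two, and for top-degree differential forms in dimension three, where the Griffiths group appears.
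\end{abstract}
\maketitle

\section{Introduction and statement of results}

A Hecke operator carries the poles of a meromorphic modular form to new places or raises their order, so a form with a pole is never an eigenform. The Hecke theory of such forms has therefore been built on quotient spaces. Guerzhoy \cite{Gu} divided weakly holomorphic forms of weight $2k$ by the image of Bol's operator $D^{2k-1}$, where $D:=q\frac{d}{dq}$, and found the classical eigenvalues in the quotient (see also \cite{BGKO}). Bringmann, Kane, and Mertens \cite{BKM} allowed poles in the upper half-plane. They divided the span of the Hecke translates of an elliptic Poincar\'e series by a subspace modelled on the relations of Gross and Zagier, and obtained a copy of the space $S_{2k}$ of cusp forms. Quotients by Bol's operator have also been related to the de Rham cohomology of punctured modular curves \cite{ALS,BFo,BH,KS,Ma}.

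All of these results concern curves. In higher dimension, Koecher's principle forces poles into the interior, the polar divisors meet one another, and much of the automorphic spectrum lives in higher coherent cohomology. Westerholt-Raum \cite{WR} used meromorphic singularities to construct mock modular forms attached to non-holomorphic Saito--Kurokawa lifts. Our aim is a Hecke theory of meromorphic forms that applies in all dimensions and accounts for all of the cohomology.

The idea is to study the relations among Hecke translates. Consider, as in \cite[Section 5.2]{BKM}, the forms of weight $-10$
\[
g:=\frac{E_4^2E_6}{\Delta^2}=q^{-2}+24q^{-1}+O(1),\qquad h:=(j-768)g=q^{-3}-252q^{-1}+O(1).
\]
In weight $2-2k$ we write $\cT_p:=p^{2k-1}T_p$. Comparing principal parts gives
\begin{equation}\label{eq:example}
g\big|(\cT_3-252)=h\big|(\cT_2+24).
\end{equation}
For any $a,b\in\C$, the equation $g'|(\cT_3-b)=h'|(\cT_2-a)$ has the trivial solutions $g'=f|(\cT_2-a)$, $h'=f|(\cT_3-b)$. The solution \eqref{eq:example} is not of this shape for any meromorphic modular form $f$ (see Section \ref{sec:examples}), and the constants in it are $\tau(2)=-24$ and $\tau(3)=252$. Thus $\Delta$ appears as a nontrivial relation among Hecke translates of meromorphic forms. We show that every coherent cohomology class on every connected Shimura variety appears in a similar way.

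Let $G$ be a simply connected semisimple group over $\Q$, none of whose $\Q$-simple factors is compact over $\R$. Suppose that its symmetric space $X=G(\R)/K_\infty$ is Hermitian, of complex dimension $n\ge1$. Let $\Ga\subset G(\Q)$ be a congruence subgroup and $S:=\Ga\backslash X$. A \emph{weight} is a finite-dimensional representation $\rho$ of $K_\infty$. It determines an automorphic vector bundle $\cV_\rho$ on $S$, and the space $\M_\rho$ of \emph{meromorphic automorphic forms} consists of the rational sections of $\cV_\rho$. We write
\[
H^i_\rho:=H^i\big(\ol S,\cV_\rho^{\can}\big)
\]
for the cohomology of the canonical extension to a toroidal compactification $\ol S$. These spaces are finite-dimensional, and $H^0_\rho$ is the space of holomorphic automorphic forms.

We call a prime $p$ \emph{good} if $G$ splits over $\Q_p$, the closure of $\Ga$ in $G(\A_f)$ is a product $K_p\times K^p$ with $K_p$ hyperspecial, and $p>2h_G-2$. Here $h_G$ is the largest Coxeter number of a simple factor of $G_\C$. The good primes have positive density, and for $\Ga=\Sp_{2g}(\Z)$ they are the primes $p\ge4g-1$. Fix a set $\cP$ of $r\ge1$ good primes, and let $\T=\bigotimes_{p\in\cP}\T_p$ be the tensor product of their spherical Hecke algebras over $\C$.

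An element of a $\T$-module $M$ is \emph{Hecke-finite} if it generates a finite-dimensional submodule, that is, if it is a sum of generalized eigenvectors. These elements form a submodule $M_{\fin}$. We denote the right derived functors of $M\mapsto M_{\fin}$ by $H^i_{\fin}(M)$. Equivalently, $H^i_{\fin}(M)$ is the direct sum of the $i$-th local cohomology modules of $M$ at the maximal ideals of $\T$.

\begin{theorem}\label{thm:main}
For every weight $\rho$ and every $0\le i<r$, there is a canonical isomorphism of $\T$-modules
\[
H^i_{\fin}(\M_\rho)\cong H^i_\rho.
\]
It also commutes with the Hecke operators at the primes outside $\cP$.
\end{theorem}

The left-hand side involves only the generic point of $S$. With any $n+1$ good primes, it recovers the cohomology in all degrees, whether or not $S$ is compact. To state some consequences, let $\C_\lambda$ be the one-dimensional module given by a system of eigenvalues $\lambda:\T\to\C$.

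\begin{corollary}\label{cor:main}\leavevmode
\begin{enumerate}[leftmargin=*,label=\textnormal{(\arabic*)}]
\item Suppose that $i<r$ and that $\lambda$ does not occur in $H^j_\rho$ for $j<i$. Then $\Ext^i_\T(\C_\lambda,\M_\rho)$ is isomorphic to the $\lambda$-eigenspace of $H^i_\rho$.
\item Let $G=\Sp_{2g}$, so that $n=g(g+1)/2$, and let $r>n$. For every $k\in\Z$, the space $H^n_{\fin}(\M_{g+1-k})$ is dual to the space of Siegel cusp forms of weight $k$.
\item Let $r\ge2$, and let $M$ be any $\T$-module containing $\M_\rho$. Every $\Phi\in M$ that is Hecke-finite modulo $\M_\rho$ determines a class in $H^1_\rho$. This class vanishes if and only if $\Phi\in\M_\rho+M_{\fin}$. Every class in $H^1_\rho$ arises from some $M$ and $\Phi$.
\end{enumerate}
\end{corollary}

Part (1) explains relations such as \eqref{eq:example}. For $g=1$, part (2) gives the copy of $S_{2k}$ on which \cite{BKM} is based. Part (3) constructs the shadow of a mock modular form \cite{BF} from Hecke operators alone, in any dimension.

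We next turn to Guerzhoy's quotient. Suppose that $\Ga$ is neat, and let $V$ be an irreducible algebraic representation of $G_\C$. The dual BGG complex of Faltings \cite{Fa} computes the cohomology of the local system $V$ by automorphic vector bundles and differential operators. Let $\cV_\rho$ be its term in degree $n$, and let $\J_\rho\subset\M_\rho$ be the image of the last differential on rational sections. For modular curves, $\J_{2k}=D^{2k-1}\M_{2-2k}$. For Hilbert modular surfaces,
\[
\J_{(k_1,k_2)}=D_1^{k_1-1}\M_{(2-k_1,k_2)}+D_2^{k_2-1}\M_{(k_1,2-k_2)}.
\]
If $V$ is trivial, then $\M_\rho$ consists of the rational $n$-forms and $\J_\rho$ of the exact ones. Restriction to the generic point maps $H^n(S,V)$ to $\M_\rho/\J_\rho$, and we denote the image by $\ol H{}^n(S,V)$. Finally, let $\Griff^2(S)$ be the group of homologically trivial cycles of codimension two modulo algebraic equivalence, tensored with $\C$.

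\begin{theorem}\label{thm:bol}
Every Hecke-finite class in $\M_\rho/\J_\rho$ has residue zero along every irreducible divisor of $S$. Moreover, the following hold.
\begin{enumerate}[leftmargin=*,label=\textnormal{(\arabic*)}]
\item If $n\le2$, then $(\M_\rho/\J_\rho)_{\fin}=\ol H{}^n(S,V)$.
\item If $n=3$ and $V$ is trivial, then there is an exact sequence
\[
0\to\ol H{}^3(S,\C)\to(\M_\rho/\J_\rho)_{\fin}\to\Griff^2(S)_{\fin}\to0.
\]
\end{enumerate}
\end{theorem}

The last term in (2) can be nonzero. Thus Guerzhoy's description of the eigenforms extends to surfaces, while in dimension three algebraic cycles contribute further Hecke-finite classes.

To prove Theorem \ref{thm:main}, we compute the cohomology by a complex of principal parts along all subvarieties, including those in the boundary. We then show that each good prime contributes at least one to the depth of these principal parts as a $\T$-module. The complex is Grothendieck's \cite{RD}. Cousin complexes for a different, $p$-adic filtration are central to the work of Boxer and Pilloni \cite{BP}. Our local argument adapts Casselman's canonical lifts, which Kato and Takano \cite{KT} used to study the support of functions on $p$-adic symmetric spaces. For related results on Hecke modules of functions on spherical varieties, see \cite{Sa}.

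Section \ref{sec:prelim} recalls the required facts about compactifications, Hecke algebras, and duality. Section \ref{sec:orbits} contains the depth estimate. In Section \ref{sec:proofs} we apply it to principal parts and prove the results above. Section \ref{sec:examples} returns to \eqref{eq:example} and gives an example in dimension three.

\section{Preliminaries}\label{sec:prelim}

\subsection{Automorphic bundles and cusp forms}

We add a subscript $\Ga$ when the level varies. Geometric constructions are made at neat level. At other levels, the associated vector spaces are defined by taking invariants from a neat normal congruence subgroup.

Let $S^*$ be the Baily--Borel compactification. Let $\pi:\ol S\to S^*$ be a smooth projective toroidal compactification whose boundary $\partial$ has simple normal crossings \cite{AMRT}. An automorphic bundle $\cE$ has a canonical extension $\cE^{\can}$ \cite{Mu} and a subcanonical extension $\cE^{\sub}:=\cE^{\can}(-\partial)$. From now on, put
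\[
\cE:=\cV_\rho^\vee\otimes\Omega^n,\qquad \cS_\Ga:=\pi_*\cE^{\sub}.
\]
The coherent sheaf $\cS_\Ga$ is the sheaf of cusp forms on $S^*_\Ga$. It is independent of $\ol S$ and compatible with translation by $G(\Q)$. For $\Ga'\subset\Ga$, the finite map $f:S^*_{\Ga'}\to S^*_\Ga$ gives a trace $\Tr:f_*\cS_{\Ga'}\to\cS_\Ga$. If $\Ga'$ is normal in $\Ga$, then $\cS_\Ga=(f_*\cS_{\Ga'})^{\Ga/\Ga'}$. See \cite[Section 2]{Ha} for the functoriality of these extensions.

We use the relative vanishing theorem, which states that $R^i\pi_*\cE^{\sub}=0$ for $i>0$ \cite[Section 4]{La}. Since $(\Omega^n)^{\sub}$ is the canonical sheaf of $\ol S$, Serre duality then gives
\begin{equation}\label{eq:serre}
H^i_\rho\cong H^{n-i}(S^*_\Ga,\cS_\Ga)^\vee.
\end{equation}
Pullback on the left is dual to the trace on the right.

\subsection{Operators}

By strong approximation \cite[Theorem 7.12]{PR}, $G(\Q)$ is dense in $G(\A_f)$. Hence a representation $C$ of $G(\Q)$ in which each vector is fixed by a congruence subgroup extends uniquely to a smooth representation of $G(\A_f)$. This defines the action of $\T$ on $C^\Ga$.

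The algebra $\T$ is commutative and finitely generated, and
\begin{equation}\label{eq:limit}
H^i_{\fin}(M)=\varinjlim_{\mathfrak a}\Ext^i_\T(\T/\mathfrak a,M),
\end{equation}
where $\mathfrak a$ runs over the ideals of finite codimension. The functor $M\mapsto M_{\fin}$ preserves injective modules. If $M=M_{\fin}$, then $H^i_{\fin}(M)=0$ for $i>0$ (see \cite[Chapters 1 and 2]{BS}).

For a good prime $p$, write $G_p:=G(\Q_p)$ and choose a Chevalley model with $K_p=G(\Z_p)$. Let $B$ be a Borel subgroup containing a split maximal torus, $N$ its unipotent radical, $N^-$ the opposite group, and $I\subset K_p$ the corresponding Iwahori subgroup. Fix $t$ in the torus with $|\alpha(t)|_p<1$ for all positive roots $\alpha$. The Iwahori factorization gives, for $m\ge0$,
\begin{equation}\label{eq:iwahori}
It^mI=N(\Z_p)t^mI,\qquad It^{-m}I=N^-(p\Z_p)t^{-m}I.
\end{equation}
We write $e_J$ for the average over a compact group $J$.

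\begin{lemma}\label{lem:iwahori}
Let $C$ be a smooth representation of $G_p$, and let $v\in C^{K_p}$ be $\T_p$-finite. There is a finite-dimensional space $E\subset C^I$ containing $v$ such that $e_IxE=E$ for all $x\in G_p$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Iwahori--Hecke algebra, and put $E:=\mathcal Hv$. By a theorem of Bernstein, $\mathcal H$ is finite over its centre. A central element $z$ acts on $v$ as $e_{K_p}ze_{K_p}\in\T_p$, so $E$ is finite-dimensional. By the Iwahori--Matsumoto relations, the characteristic function of $IxI$ is invertible in $\mathcal H$. It acts on $E$ as a positive multiple of $e_Ix$. Both facts about $\mathcal H$ can be found in \cite{HKP}.
\end{proof}

\subsection{Principal parts}\label{sec:cousin}

Let $\cK^\bullet_\Ga$ be the canonical residual complex of $S^*_\Ga$, placed in degrees $0,\dots,n$ \cite[Chapters VI and VII]{RD}. Its term $\cK^j_\Ga$ is the direct sum, over the scheme-theoretic points $z$ of codimension $j$, of injective hulls $\cK_z$ of their residue fields. In particular, $\cK^0_\Ga$ is the sheaf of rational $n$-forms. Define
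\[
C^j_\Ga:=\Hom\big(\cS_\Ga,\cK^j_\Ga\big)=\bigoplus_{\operatorname{codim}z=j}\Hom_{\cO_z}(\cS_{\Ga,z},\cK_z).
\]
Grothendieck duality and \eqref{eq:serre} give
\begin{equation}\label{eq:cousin}
C^0_\Ga=\M_\rho,\qquad H^i(C^\bullet_\Ga)=H^i_\rho.
\end{equation}
The first differential sends a form to its principal parts along divisors.

For a finite surjective map $f$, the direct image of the residual complex of the source is $\mathcal Hom(f_*\cO,\cK^\bullet)$, where $\cK^\bullet$ is that of the target. Hence, for $\Ga'\subset\Ga$,
\begin{equation}\label{eq:finite}
C^\bullet_{\Ga'}=\Hom\big(f_*\cS_{\Ga'},\cK^\bullet_\Ga\big).
\end{equation}
Composition with $\Tr$ defines a pullback $C^\bullet_\Ga\to C^\bullet_{\Ga'}$, which is the usual inclusion in degree zero. If $\Ga'$ is normal in $\Ga$, it is an isomorphism onto the $\Ga/\Ga'$-invariants. Thus $C^\bullet:=\varinjlim_\Ga C^\bullet_\Ga$ is a complex of smooth representations of $G(\A_f)$ whose $\Ga$-invariants are $C^\bullet_\Ga$, and \eqref{eq:cousin} is Hecke-equivariant.

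\subsection{Fourier--Jacobi expansions}\label{sec:FJ}

We recall the following facts from \cite[Chapter III]{AMRT} and \cite[Section 3]{Mu}. Let $F$ be a proper rational boundary component of $X$, and let $Y\subset S^*_\Ga$ be the corresponding stratum. Let $Q$ be the parabolic subgroup normalizing $F$, let $U$ be the centre of its unipotent radical, and put $\Lambda:=\Ga\cap U(\Q)$.

The realization of $X$ as a Siegel domain gives coordinates $(u,y)$ with $u\in U(\C)$, and an open cone in $U(\R)$ preserved by $Q(\Q)$. It also gives a $U(\C)$-invariant trivialization of $\cE$, which defines $\cE^{\can}$. Let $\Lambda_+$ be the set of linear forms on $U(\R)$ that are integral on $\Lambda$ and nonnegative on the cone. A section of $\pi_*\cE^{\can}$, or a function, that is regular at a point of $Y$ has an expansion
\[
\sum_{\psi\in\Lambda_+}s_\psi(y)q^\psi,\qquad q^\psi:=e^{2\pi i\psi(u)},
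\]
near each point of $F$ above it. A nonzero $\psi\in\Lambda_+$ is positive on the open cone, so $q^\psi$ vanishes on $\pi^{-1}(Y)$ in each toric chart. Sections of $\cS_\Ga$ have $s_0=0$.

\section{Properties of Hecke orbits}\label{sec:orbits}

Let $\cZ$ be a set on which $G(\Q)$ acts. We say that a smooth representation $C$ of $G(\A_f)$ is \emph{graded by} $\cZ$ if, for every neat congruence subgroup $\Ga'$, it comes with a decomposition
\[
C^{\Ga'}=\bigoplus_{o\in\Ga'\backslash\cZ}C^{\Ga'}_o.
\]
We require that $\gamma C^{\Ga'}_o=C^{\gamma\Ga'\gamma^{-1}}_{\gamma o}$ for $\gamma\in G(\Q)$, and that $C^{\Ga'}_o\subset\bigoplus_{o'\subset o}C^{\Ga''}_{o'}$ for $\Ga''\subset\Ga'$. The \emph{stalk} at $Z\in\cZ$ is
\[
W_Z:=\varinjlim_{\Ga'}C^{\Ga'}_{\Ga'Z},
\]
where a transition map is inclusion followed by projection. The stabilizer $G_Z\subset G(\Q)$ of $Z$ acts on it.

Let $\g$ be the Lie algebra of $G$. Let $\mathfrak W$ be the $G$-stable complement of the invariants in the exterior algebra $\bigwedge^\bullet\g$. It is a vector space over $\Q$. The goal of this section is the following estimate.

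\begin{proposition}\label{prop:depth}
Let $C$ be graded by $\cZ$. Suppose that each $Z\in\cZ$ satisfies one of the following conditions.
\begin{enumerate}[leftmargin=*,label=\textnormal{(\Alph*)}]
\item The $G_Z$-orbit of some nonzero $w\in\mathfrak W$ is contained in a lattice.
\item We have $G_Z=Q(\Q)$ for a proper parabolic subgroup $Q$. If $U$ is the centre of its unipotent radical and $p\in\cP$, then every vector of $W_Z$ is killed by $e_J$ for some compact open subgroup $J\subset U(\Q_p)$.
\end{enumerate}
Then $H^i_{\fin}(C^\Ga)=0$ for $i<r$.
\end{proposition}

We first express $C$ through induced representations. For a closed subgroup $H$ of a locally profinite group $G'$ and a smooth representation $W$ of $H$, let $\ind_H^{G'}W$ denote compact induction. It consists of the smooth functions $\varphi:G'\to W$ with $\varphi(hx)=h\varphi(x)$ whose support is compact modulo $H$. The group $G'$ acts by right translation, and the functor $\ind_H^{G'}$ is exact.

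\begin{lemma}\label{lem:induced}
If $C$ is graded by $\cZ$, then
\[
C\cong\bigoplus_{Z\in G(\Q)\backslash\cZ}\ind_{\ol{G_Z}}^{G(\A_f)}W_Z,
\]
where the closure is taken in $G(\A_f)$.
\end{lemma}

\begin{proof}
The representation is a direct sum over the $G(\Q)$-orbits, so we may assume that $\cZ=G(\Q)Z$. If $K'$ is the closure of $\Ga'$, then strong approximation identifies
\[
\ol{G_Z}\backslash G(\A_f)/K'=G_Z\backslash G(\Q)/\Ga'=\Ga'\backslash\cZ,
\]
where the last map sends $\gamma$ to $\gamma^{-1}Z$. The projections onto the summands therefore make $C$ a nondegenerate module over $C_c^\infty(\ol{G_Z}\backslash G(\A_f))$, compatibly with translation. Such a module is the space of compactly supported sections of an equivariant sheaf, and hence is compactly induced from its stalk at the base point \cite[1.14 and 2.23]{BZ}. This stalk is $W_Z$.
\end{proof}

The next lemma treats a single prime. It is important that no finiteness is assumed of $W$.

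\begin{lemma}\label{lem:local}
Let $p$ be good, $H\subset G_p$ a closed subgroup, and $W$ a smooth representation of $H$. Suppose that one of the following holds.
\begin{enumerate}[leftmargin=*,label=\textnormal{(\alph*)}]
\item Some nonzero $w\in\mathfrak W\otimes\Q_p$ has a bounded $H$-orbit.
\item The group $H$ is parabolic, and every vector of $W$ is killed by $e_J$ for some compact subgroup $J$ of its unipotent radical.
\end{enumerate}
Then $(\ind_H^{G_p}W)^{K_p}$ has no nonzero $\T_p$-finite vector.
\end{lemma}

\begin{proof}
Let $\varphi$ be a $\T_p$-finite vector, and let $E$ be as in Lemma \ref{lem:iwahori}. For every $m\in\Z$ there is a $\varphi_m\in E$ with $\varphi=e_It^m\varphi_m$. Fix $x\in G_p$. We show that $\varphi(x)=0$. Since $\varphi$ is right $K_p$-invariant, we may replace $x$ by any element of $xK_p$.

(a) After projecting, we may assume that $w$ lies in an irreducible summand $\mathfrak V$ of $\mathfrak W\otimes\Q_p$. Let $\ell\in\mathfrak V^\vee$ be a highest weight vector, of weight $\chi$. Since $\chi$ is dominant and nonzero, $|\chi(t)|_p<1$. Put
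\[
\beta(y):=\langle y\ell,w\rangle\qquad(y\in G_p).
\]
The functions in $E$ are supported in $H\Omega$ for a single compact set $\Omega$. Since $Hw$ is bounded, $|\beta|_p$ is bounded on $H\Omega$.

Let $\mathfrak L$ be the $\Z_p$-span of $K_p\ell$. It is a lattice in $\mathfrak V^\vee$, because $K_p$ is compact and Zariski dense. We claim that $N^-(p\Z_p)$ acts trivially on $\mathfrak L/p\mathfrak L$. Every weight of $\bigwedge^\bullet\g$ is a sum of distinct roots. Its pairing with a coroot is therefore bounded in absolute value by twice the height of the dominant conjugate of that coroot, and so by $2h_G-2$. It follows that each root subgroup acts on $\mathfrak V^\vee$ by a polynomial
\[
x_\alpha(s)=1+sX_1+\dots+s^{2h_G-2}X_{2h_G-2}.
\]
Its values at $s=0,1,\dots,2h_G-2$ preserve $\mathfrak L$. The corresponding Vandermonde determinant is a unit, as $p>2h_G-2$, so each $X_i$ preserves $\mathfrak L$. Taking $s\in p\Z_p$ proves the claim.

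Now choose $x$ within its coset so that $|\beta(x)|_p$ is maximal. Then $\beta(x)\ne0$, and $|\langle x\ell',w\rangle|_p\le|\beta(x)|_p$ for all $\ell'\in\mathfrak L$. For $u\in N^-(p\Z_p)$ we have $u\ell-\ell\in p\mathfrak L$, and hence
\[
|\beta(xut^{-m})|_p=|\chi(t)|_p^{-m}|\beta(xu)|_p=|\chi(t)|_p^{-m}|\beta(x)|_p.
\]
For large $m$, none of the points $xut^{-m}$ lies in $H\Omega$. By \eqref{eq:iwahori}, $\varphi(x)$ is the average of $\varphi_{-m}$ over these points. Thus $\varphi(x)=0$.

(b) By the Iwasawa decomposition, we may choose $x$ within its coset so that $xBx^{-1}\subset H$. Then $xNx^{-1}$ contains the unipotent radical of $H$. The compact open subgroups $J_m:=xt^{-m}N(\Z_p)t^mx^{-1}$ of $xNx^{-1}$ increase with $m$ and exhaust it. By \eqref{eq:iwahori},
\[
\varphi(x)=\int_{N(\Z_p)}\varphi_m(xut^m)\,du=(xt^mx^{-1})\,e_{J_m}\big(\varphi_m(x)\big)\qquad(m\ge0).
\]
The vectors $\varphi_m(x)$ lie in a fixed finite-dimensional subspace of $W$, and $e_{J_m}$ kills this subspace for large $m$. Again $\varphi(x)=0$.
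\end{proof}

We now add the primes one at a time.

\begin{proof}[Proof of Proposition \ref{prop:depth}]
By \eqref{eq:limit} and induction on the length of $\T/\mathfrak a$, it suffices to prove that
\begin{equation}\label{eq:ext}
\Ext^i_\T(\C_\lambda,C^\Ga)=0\qquad\text{for all $\lambda$ and all $i<r$.}
\end{equation}
Since $\T$ is Noetherian, these functors commute with direct sums. By Lemma \ref{lem:induced}, we may thus assume that $C$ is induced from a single stalk $W_Z$. We use induction on $r$, the case $r=0$ being empty.

Choose $p\in\cP$, and write $\T=\T_p\otimes\T'$ and $\lambda=\lambda_p\otimes\lambda'$. In case (A), let $H$ be the closure of $G_Z$ in $G_p$. In case (B), let $H:=Q(\Q_p)$. Induction in stages gives
\[
C=\ind_H^{G_p}W',\qquad W':=\ind_{\ol{G_Z}}^{H\times G(\A_f^p)}W_Z,
\]
and $G(\A_f^p)$ acts on $C$ through its action on $W'$. Resolve $\C_{\lambda'}$ by free $\T'$-modules of finite rank. Compact induction and $K_p$-invariants are exact, so
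\begin{equation}\label{eq:stages}
\Ext^b_{\T'}(\C_{\lambda'},C^\Ga)=\big(\ind_H^{G_p}W_b\big)^{K_p},\qquad W_b:=\Ext^b_{\T'}\big(\C_{\lambda'},(W')^{K^p}\big).
\end{equation}

In case (A), the pair $(H,W_b)$ satisfies hypothesis (a) of Lemma \ref{lem:local}. In case (B), we check hypothesis (b). The group $U(\Q_p)$ is contained in $\ol{G_Z}$, since $U(\Q)$ is dense in $U(\A_f)$, and it is normal in $H\times G(\A_f^p)$. A function $\varphi\in W'$ is supported in $\ol{G_Z}\,\Omega$ for some compact $\Omega$, on which it takes finitely many values. Hence
\[
(e_J\varphi)(x)=e_{xJx^{-1}}\big(\varphi(x)\big)=0\qquad(x\in\Omega)
\]
for a sufficiently large compact open $J\subset U(\Q_p)$, and so $e_J\varphi=0$. This property passes to $W_b$, which is a subquotient of a finite sum of copies of $W'$.

Consider now the spectral sequence
\[
\Ext^a_{\T_p}\big(\C_{\lambda_p},\Ext^b_{\T'}(\C_{\lambda'},C^\Ga)\big)\Longrightarrow\Ext^{a+b}_\T(\C_\lambda,C^\Ga).
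\]
The terms with $b<r-1$ vanish by induction. Those with $a=0$ vanish by \eqref{eq:stages} and Lemma \ref{lem:local}. This proves \eqref{eq:ext}.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:bol}}\label{sec:proofs}

Let $\cZ_{\mathrm{int}}$ be the set of irreducible analytic components of the preimages in $X$ of proper irreducible closed subvarieties of $S_\Ga$. This set is independent of $\Ga$ and stable under $G(\Q)$. Its $\Ga$-orbits correspond to the points of $S_\Ga$ other than the generic point. Let $\cZ_\partial$ be the set of proper rational boundary components, whose $\Ga$-orbits correspond to the boundary strata of $S^*_\Ga$.

For $j\ge1$, the representation $C^j$ is then graded by $\cZ_{\mathrm{int}}\sqcup\cZ_\partial$, where we collect all points of a boundary stratum into one summand. The next two lemmas verify the hypotheses of Proposition \ref{prop:depth}. In their proofs, $\Ga$ denotes an arbitrary neat congruence subgroup.

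\begin{lemma}\label{lem:interior}
Every $Z\in\cZ_{\mathrm{int}}$ satisfies condition \textnormal{(A)}.
\end{lemma}

\begin{proof}
Let $L$ be the stabilizer of $Z$ in $G(\R)$, and put $\Ga_Z:=\Ga\cap L$. The closed subgroup $L$ acts properly on $Z$. It preserves the volume induced by the invariant metric of $X$, which is the counting measure if $Z$ is a point. The quotient $\Ga_Z\backslash Z$ maps generically injectively onto an algebraic subvariety of $S_\Ga$. It has finite volume, because by the Schwarz lemma the metric is dominated by a Poincar\'e metric near the boundary of a smooth compactification of the smooth locus.

We first show that $L$ is unimodular. Let $\mu$ be a left Haar measure and $\mathfrak F\subset L$ a fundamental domain for the left action of $\Ga_Z$. Choose a nonempty relatively compact open set $\Omega\subset Z$. By unfolding,
\begin{align*}
\mu(\mathfrak F)\vol(\Omega)&=\int_{\Ga_Z\backslash Z}\mu\{l\in L:z\in l\Omega\}\,dz\\
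&\le\vol(\Ga_Z\backslash Z)\,\mu\{l\in L:l\Omega\cap\Omega\ne\emptyset\}<\infty.
\end{align*}
Every right translate of $\mathfrak F$ is again a fundamental domain, and so has the same finite positive measure. Hence $L$ is unimodular and $\Ga_Z$ is a lattice in it. In particular, $L$ acts by $\pm1$ on the top exterior power of its Lie algebra $\mathfrak l$.

Suppose that $\mathfrak l$ is not an ideal of $\g_\R$. Then its top exterior power is not $G$-invariant, so it has nonzero projection to $\mathfrak W\otimes\R$. This projection is fixed by a subgroup of index at most two in $G_Z$. That subgroup acts by rational matrices, so it also fixes a nonzero $w\in\mathfrak W$. The orbit $G_Zw$ is finite, and (A) holds.

Suppose instead that $\mathfrak l$ is an ideal. Then the identity component $L^\circ$ is a product of simple factors of $G(\R)$. If it contained a noncompact real factor of every $\Q$-simple factor of $G$, then $\Ga L^\circ$ would be dense in $G(\R)$ by strong approximation. This is impossible, since $\Ga L^\circ$ preserves the proper closed subset $\Ga Z$ of $X$. Hence there is a $\Q$-simple factor $G_1$ none of whose noncompact real factors lies in $L^\circ$.

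The open subgroup $\Ga_ZL^\circ$ has finite index in $L$, because $\Ga_Z$ is a lattice. Moreover, $G_1(\Q)$ injects into each real factor of $G_1$, so $G(\Q)\cap L^\circ$ has trivial projection to $G_1$. The finite-index subgroup $G_Z\cap\Ga_ZL^\circ$ of $G_Z$ therefore has the same projection to $G_1$ as $\Ga_Z$. Since $\Ga$ preserves a lattice in $\g$, any nonzero $w$ in the Lie algebra of $G_1$ satisfies (A).
\end{proof}

At the cusp of a modular curve, a high power of the operator $U_p$ kills any given principal part. The following lemma extends this observation.

\begin{lemma}\label{lem:boundary}
For each representation $C^j$ with $j\ge1$, every $F\in\cZ_\partial$ satisfies condition \textnormal{(B)}.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{sec:FJ}. It suffices to treat a vector of $W_F$ represented by some $\mu\in\Hom(\cS_{\Ga,z},\cK_z)$ with $z\in Y$. We remove $\ol Y\setminus Y$ from $S^*_\Ga$, so that $Y$ is closed. Let $\cJ$ be its ideal, and let $\cI$ be the ideal of the reduced subscheme $\pi^{-1}(Y)$.

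Since $\cS_{\Ga,z}$ is finitely generated, $\mu$ kills $\cJ^c\cS_{\Ga,z}$ for some $c$. The ideal $\cJ\cO_{\ol S}$ contains a power of $\cI$, and $\bigoplus_b\pi_*(\cJ^b\cE^{\can})$ is finite over the Rees algebra of $\cJ$ \cite[3.3.2]{EGA}. Together with the Artin--Rees lemma, this allows us to choose $a$ so that
\begin{equation}\label{eq:AR}
\cS_\Ga\cap\pi_*\big(\cI^{p^a}\cE^{\can}\big)\subset\cJ^c\cS_\Ga.
\end{equation}
Put
\[
\Ga':=\bigcap_{u\in p^{-a}\Lambda}u\Ga u^{-1},\qquad A:=p^{-a}\Lambda/\Lambda.
\]
The finite group $A$ acts on $S^*_{\Ga'}$ and fixes pointwise the stratum $Y'$ belonging to $F$. Let $f:S^*_{\Ga'}\to S^*_\Ga$ be the projection, and let $\mu'$ be the component along $Y'$ of the pullback of $\mu$. We show that $e_A\mu'=0$. This gives (B), with $J$ the closure of $p^{-a}\Lambda$ in $U(\Q_p)$.

The set $f^{-1}(Y)$ is a disjoint union of strata, and $f_*\cS_{\Ga'}/\cJ^cf_*\cS_{\Ga'}$ decomposes accordingly. Let $\Tr'$ be the projection onto the summand for $Y'$, followed by the trace to $\cS_\Ga/\cJ^c\cS_\Ga$. By the description of pullback in Section \ref{sec:cousin}, the value of $\mu'$ on $s\in(f_*\cS_{\Ga'})_z$ is the homomorphism
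\begin{equation}\label{eq:muprime}
(f_*\cO)_z\to\cK_z,\qquad\phi\mapsto\mu\big(\Tr'(\phi s)\big).
\end{equation}
Near a general closed point of the closure of $z$, the class $\Tr'(\phi s)$ is represented by the analytic germ of a cusp form
\begin{equation}\label{eq:localtrace}
\sum_{\gamma\in(\Ga'\cap Q)\backslash(\Ga\cap Q)}(\phi s)\big|\gamma.
\end{equation}

Suppose that $s$ is $A$-invariant. Then its Fourier--Jacobi exponents along $F$ lie in $p^a(\Lambda_+\setminus\{0\})$, while those of $\phi$ lie in $\Lambda_+$. Both sets are stable under $\Ga\cap Q$. Thus every exponent in \eqref{eq:localtrace} has the form $p^a\psi+\psi'$ with $\psi,\psi'\in\Lambda_+$ and $\psi\ne0$. As $q^\psi$ lies in $\cI$, the germ \eqref{eq:localtrace} is a section of $\cI^{p^a}\cE^{\can}$. Analytification is faithfully flat and commutes with $\pi_*$, so \eqref{eq:AR} gives $\Tr'(\phi s)=0$. By \eqref{eq:muprime}, $\mu'(s)=0$.

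The points above $z$ lie in a common $A$-stable affine open set, and we have shown that $\mu'$ kills all invariant sections on this set. Now apply the identification \eqref{eq:finite} to the quotient map $f':S^*_{\Ga'}\to S^*_{\Ga'}/A$ in place of $f$. It is $A$-equivariant, and it turns $\mu'$ into a homomorphism on $f'_*\cS_{\Ga'}$ that vanishes on the invariants. The average of such a homomorphism over $A$ is zero.
\end{proof}

The main results now follow from the depth estimate.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:depth} and Lemmas \ref{lem:interior} and \ref{lem:boundary} give
\begin{equation}\label{eq:vanish}
H^i_{\fin}(C^j_\Ga)=0\qquad\text{for $j\ge1$ and $i<r$.}
\end{equation}
Write $\mathbb H^i_{\fin}$ for the hyperderived functors of $M\mapsto M_{\fin}$. By \eqref{eq:vanish}, the subcomplex $C^{\ge1}_\Ga$ has $\mathbb H^i_{\fin}(C^{\ge1}_\Ga)=0$ for $i\le r$. The exact sequence of complexes
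\[
0\to C^{\ge1}_\Ga\to C^\bullet_\Ga\to\M_\rho\to0
\]
therefore gives $\mathbb H^i_{\fin}(C^\bullet_\Ga)\cong H^i_{\fin}(\M_\rho)$ for $i<r$.

On the other hand, the cohomology of $C^\bullet_\Ga$ is finite-dimensional by \eqref{eq:cousin}. The spectral sequence $H^a_{\fin}(H^b_\rho)\Rightarrow\mathbb H^{a+b}_{\fin}(C^\bullet_\Ga)$ is thus concentrated in $a=0$, so $\mathbb H^i_{\fin}(C^\bullet_\Ga)\cong H^i_\rho$. The Hecke operators outside $\cP$ are $\T$-linear endomorphisms of $C^\bullet_\Ga$, and so they commute with both isomorphisms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) Use the spectral sequence
\[
\Ext^a_\T\big(\C_\lambda,H^b_{\fin}(\M_\rho)\big)\Longrightarrow\Ext^{a+b}_\T(\C_\lambda,\M_\rho).
\]
By Theorem \ref{thm:main} and the hypothesis, the rows $b<i$ vanish. The only remaining term of total degree $i$ is $\Hom_\T(\C_\lambda,H^i_\rho)$.

(2) Here $\cE$ is the line bundle of weight $k$. Apply Theorem \ref{thm:main} and \eqref{eq:serre} with $i=n$.

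(3) The class of $\Phi$ is its image under the connecting map in the exact sequence
\[
M_{\fin}\to(M/\M_\rho)_{\fin}\to H^1_{\fin}(\M_\rho)\to H^1_{\fin}(M).
\]
Exactness gives the criterion for vanishing. The connecting map is surjective if $M$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bol}]
For a point $z$ of $S$, let $H^i(z,V)$ be the direct limit of the cohomology groups of the nonempty Zariski open subsets of its closure. The dual BGG complex is quasi-isomorphic to the algebraic de Rham complex of $V$ \cite{Fa}. By Deligne's comparison theorem \cite{De}, it follows that $\M_\rho/\J_\rho=H^n(\eta,V)$, where $\eta$ is the generic point. This is the term $E_1^{0,n}$ of the coniveau spectral sequence \cite{BO}
\[
E_1^{a,b}=\bigoplus_{\operatorname{codim}z=a}H^{b-a}(z,V)\Longrightarrow H^{a+b}(S,V),
\]
which is compatible with pullback and trace along finite \'etale maps.

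For $a\ge1$, the direct limit of $E_1^{a,b}$ over all levels is graded by $\cZ_{\mathrm{int}}$, and its $\Ga$-invariants are $E_1^{a,b}$. Proposition \ref{prop:depth} and Lemma \ref{lem:interior} give $(E_1^{1,n})_{\fin}=0$. The residue map $d_1:E_1^{0,n}\to E_1^{1,n}$ therefore kills every Hecke-finite class, and
\[
(\M_\rho/\J_\rho)_{\fin}=(E_2^{0,n})_{\fin}.
\]

Since $E_1^{a,b}=0$ for $b<a$, the differential $d_s$ on $E_s^{0,n}$ vanishes if $2s>n+1$. For $n\le2$ we obtain $E_2^{0,n}=E_\infty^{0,n}=\ol H{}^n(S,V)$. This space is finite-dimensional, which proves (1).

Let $n=3$ and $V=\C$. By \cite[Section 7]{BO}, $E_2^{2,2}$ is the space of cycles of codimension two modulo algebraic equivalence, and the edge map to $H^4(S,\C)$ is the cycle class map. Its kernel is the image of $d_2$. We thus have an exact sequence
\[
0\to\ol H{}^3(S,\C)\to E_2^{0,3}\xrightarrow{\ d_2\ }\Griff^2(S)\to0.
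\]
The first term is finite-dimensional, so its $H^1_{\fin}$ vanishes. The sequence therefore remains exact on Hecke-finite parts, which proves (2).
\end{proof}

\begin{remark}
For $n\le2$, Theorem \ref{thm:bol} shows that every system of eigenvalues in $\M_\rho/\J_\rho$ occurs in $H^n(S,V)$. We do not prove this for $n\ge3$. For $n=3$ and trivial $V$, it is equivalent to the statement that every system of eigenvalues in $\Griff^2(S)$ occurs in $H^3(S,\C)$.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Relations attached to elliptic cusp forms}

Let $\Ga=\SL_2(\Z)$ and $k\ge2$. The complex of Section \ref{sec:cousin} gives the exact sequence
\[
0\to\M_{2-2k}\to C^1_\Ga\to S_{2k}^\vee\to0,
\]
where $C^1_\Ga$ is the space of all principal parts. The principal parts at $i\infty$ correspond to the harmonic Maass forms with cuspidal shadow. Restricting the sequence to them gives the description of $S_{2k}$ in \cite[Lemma 4.3]{BKM}.

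The group $\GL_2^+(\Q)$ also acts on $C^\bullet$, so the classical operators $\cT_p$ act on this sequence, and $\T_p$ acts through $\C[\cT_p^2]$. Local cohomology is unchanged by a finite extension of the base ring. We may therefore replace $\T$ by $\C[\cT_p,\cT_\ell]$ in Corollary \ref{cor:main}(1), for any distinct odd primes $p$ and $\ell$. Computing $\Ext^1$ with the Koszul complex, we find for all $a,b\in\C$ that
\[
\frac{\big\{(g',h')\in\M_{2-2k}^2:\ g'|(\cT_\ell-b)=h'|(\cT_p-a)\big\}}{\big\{\big(f|(\cT_p-a),\,f|(\cT_\ell-b)\big):\ f\in\M_{2-2k}\big\}}
\]
is dual to the space of $F\in S_{2k}$ with $F|T_p=aF$ and $F|T_\ell=bF$. So a nontrivial relation exists exactly when $a$ and $b$ are the eigenvalues of a cusp form.

The relation \eqref{eq:example} involves the prime $2$, but its nontriviality can be checked at the good prime $3$. Suppose that $h=f|(\cT_3-252)$ with $f\in\M_{-10}$. The principal part of $f$ minus $q^{-1}$ is then an element of $C^1_\Ga$ killed by $\cT_3-252$. By \eqref{eq:vanish}, it is zero. Hence $f\Delta$ is a weakly holomorphic form of weight two with constant term $1$, contradicting the residue theorem.

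\subsection{A Hecke-finite class attached to an algebraic cycle}

Let $G=\SL_2^3$ and $\Ga=\Ga(8)^3$, so that $S=Y(8)^3$. For trivial $V$, the weight is $(2,2,2)$ and
\[
\J_{(2,2,2)}=D_1\M_{(0,2,2)}+D_2\M_{(2,0,2)}+D_3\M_{(2,2,0)}.
\]
We show that $\Griff^2(S)_{\fin}\ne0$. All cycles below are taken modulo algebraic equivalence, with rational coefficients.

Jacobi's identity $\vartheta_2^4+\vartheta_4^4=\vartheta_3^4$ gives a finite map from $X(8)$ to the Fermat quartic $\mathcal F$. Let $\delta$ be the modified diagonal of Gross and Schoen \cite{GS} on $\mathcal F^3$. It is homologically trivial and lies in the summand $h^1(\mathcal F)^{\otimes3}$. Its image in the Jacobian under the sum map is
\[
[3]_*\mathcal F-3[2]_*\mathcal F+3\mathcal F.
\]
The component of this cycle on which $[m]_*$ acts by $m^3$ is three times the Ceresa cycle $\mathcal F-[-1]_*\mathcal F$. Bloch \cite{Bl} proved that the latter has infinite order modulo algebraic equivalence. So $\delta\ne0$, and its pullback $\delta'$ to $X(8)^3$ is a nonzero class in $h^1(X(8))^{\otimes3}$.

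The projector onto this summand kills every cycle supported on a fibre of a projection $X(8)^3\to X(8)$, since divisors of degree zero on a curve are algebraically trivial. Hence $\delta'$ remains nonzero on $S$. The Hecke algebra acts on the summand through the third tensor power of the endomorphism algebra of the Jacobian of $X(8)$, which is finite-dimensional. Thus $\delta'$ is Hecke-finite.

By Theorem \ref{thm:bol}(2), there is a meromorphic form of weight $(2,2,2)$ and level $8$ that is Hecke-finite modulo $\J_{(2,2,2)}$, but whose class does not come from $H^3(S,\C)$.

\end{document}
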